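\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Fully Dynamic $(1+\epsilon)$-Approximate Matchings\\
in $m^{1/2-2^{-O(\log^* m)}}$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic data structure that maintains the edges of a
$(1+\epsilon)$-approximate maximum matching of a general graph under edge
insertions and deletions. Its worst-case update time is
$O(m^{1/2-\delta}\epsilon^{-3})$, where $m$ is the current number of edges and
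$\delta=2^{-O(\log^* m)}$. For constant $\epsilon$ this improves the
$O(\sqrt m)$ bound of [Gupta, Peng, FOCS 2013] by a nearly polynomial factor.
It also improves the bound $n/2^{\Omega(\sqrt{\log n})}$ of [Liu, FOCS 2024],
which is randomized and amortized.

The result has two ingredients. One recomputes a nearly maximum matching from a
few matrix-vector products, without reading most of the graph. The other answers
such a product by looking up far fewer numbers than the matrix has entries.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In the fully dynamic matching problem a graph with $n$ vertices and $m$ edges
changes by one edge at a time, and a large matching must be available after each
change. On a static graph, a $(1+\epsilon)$-approximate maximum matching can be
found in $O(m/\epsilon)$ time \cite{MV80}. Gupta and Peng \cite{GP13} observed
that such a matching remains good for many updates, and that the static algorithm
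only needs a small core of the graph. They obtained a deterministic data
structure with worst-case update time $O(\sqrt m\,\epsilon^{-2})$.

This bound has been hard to improve. Peleg and Solomon \cite{PS16} did better on
graphs of low arboricity. For dense graphs, Assadi, Behnezhad, Khanna and Li
\cite{ABKL23} reached $n/(\log^* n)^{\Omega(1)}$ through the regularity lemma.
Liu \cite{Liu24} reduced the bipartite problem to online matrix-vector
multiplication \cite{HKNS15}. With the algorithm of Larsen and Williams
\cite{LW17}, this gave randomized amortized update time
$\epsilon^{-O(1)}n/2^{\Omega(\sqrt{\log n})}$. The frameworks of
\cite{MS25,BC25} carry bounds of this kind over to general graphs.
Behnezhad and Ghafari \cite{BG24} and Assadi, Khanna and Kiss \cite{AKK25}
bounded the update time in terms of the density of ordered Ruzsa--Szemer\'edi
graphs, but the known density bounds yield no further unconditional gain.
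Bhattacharya, Kiss and Saranurak \cite{BKS23} reached
$m^{1/2-\Omega_\epsilon(1)}$ for maintaining the \emph{size} of the matching.

For maintaining the edges, then, the best published saving is
$2^{\Omega(\sqrt{\log n})}$. It needs randomization and amortization, and it
helps only on nearly complete graphs. How far below $\sqrt m$ can one go, with
all the guarantees of \cite{GP13}? Our answer is the following.

\begin{theorem}
\label{thm:main}
There is a function $\delta(m)=2^{-O(\log^* m)}$ such that, for every
$0<\epsilon<1/2$, a deterministic algorithm maintains a
$(1+\epsilon)$-approximate maximum matching of an initially empty, fully dynamic
graph in worst-case update time
\[
O\bigl(m^{1/2-\delta(m)}\,\epsilon^{-3}\bigr),
\]
where $m$ is the current number of edges.
\end{theorem}

The saving $m^{\delta(m)}$ is eventually larger than
$m^{1/\log\log\cdots\log m}$, for any fixed number of logarithms. In terms of
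$n$, the update time is $O(n^{1-2^{-O(\log^* n)}}\epsilon^{-3})$. Behnezhad and
Ghafari \cite[Open Problem 1]{BG24} ask for a constant saving in the exponent.
Theorem~\ref{thm:main} falls short of that, since $\delta(m)$ tends to zero.

We keep the periodic rebuilding of \cite{GP13} and make each rebuild cheaper than
reading the graph. As in \cite{Liu24}, the dense part of the graph is accessed
through matrix-vector products. Section~\ref{sec:matching} gives a deterministic
reduction that works for general graphs of every density and preserves worst-case
bounds. The algorithms of \cite{Wil07,LW17} save too little for
Theorem~\ref{thm:main}, and the recent data structure of Alman and Vassilevska
Williams \cite{AV26} addresses hinted variants of the problem. We therefore prove
the tool that we need in Section~\ref{sec:thin}.

\begin{theorem}
\label{thm:thin}
There is a nondecreasing function $2\le\rho(b)=2^{O(\log^* b)}$ with the following
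property. Let $b$ be a power of two. A $0/1$ matrix with $R$ rows and $b$ columns
can be preprocessed deterministically in $O(R\,b^{\rho(b)})$ time, so that its
integer product with any vector in $\{0,1\}^b$ can be computed in
$O(R\,b^{1/8}+b^{\rho(b)})$ time.
\end{theorem}

\section{Preliminaries}
\label{sec:prelim}

We work on a word RAM with words of logarithmic length. Logarithms have base two,
$[k]=\{1,\dots,k\}$, and $\Ot$ hides factors polylogarithmic in $m/\epsilon$. In
time bounds, $m$ is read as $\max\{m,2\}$.

The size of a maximum matching of $G$ is $\mu(G)$. A matching $M$ is a
$(1+\epsilon)$-MCM if $(1+\epsilon)|M|\ge\mu(G)$. Every vertex cover has size at
least $\mu(G)$. A vertex not covered by $M$ is \emph{exposed}. A graph is
\emph{factor-critical} if deleting any one vertex leaves a graph with a perfect
matching; such a graph has an odd number of vertices. We use the following
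classical results.

\begin{fact}[\cite{MV80,GT91}]
\label{fact:static}
In a graph with $N$ vertices and $E\ge N$ edges, one can find deterministically a
$(1+\epsilon)$-MCM in $O(E/\epsilon)$ time, a maximum matching in $O(E\sqrt N)$
time, and a maximum weight matching for integer weights at most $W$ in
$E\sqrt N\log^{O(1)}(NW)$ time.
\end{fact}

\begin{fact}[Gallai--Edmonds; see \cite{LP86}]
\label{fact:ge}
Let $D$ be the set of vertices exposed by some maximum matching, and let $A$ be
the set of their neighbors outside $D$. The components of the subgraph induced by
$D$ are factor-critical. A maximum matching exposes exactly as many vertices as
the number of these components minus $|A|$. Given a maximum matching, one search
of Edmonds' algorithm finds $D$ and $A$ in near-linear time.
\end{fact}

\begin{fact}[see \cite{LP86}]
\label{fact:matroid}
The vertex sets that can be covered by a matching are the independent sets of a
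matroid. Hence, for any chain of vertex sets, a single matching covers the largest
possible number of vertices in every set of the chain.
\end{fact}

The graph is stored in persistent balanced search trees \cite{DSST89}. An update
costs $O(\log m)$ worst-case time, and earlier versions remain readable. The
maintained matching is a search tree that maps each covered vertex to its mate. As
in \cite{GP13}, a new matching is prepared in the background and then takes the
place of the old one.

\section{$(1+\epsilon)$-MCMs Using Sublinear Rebuilds}
\label{sec:matching}

\subsection{Overview}

Suppose that we know a vertex cover of size $c=O(\mu(G))$. The algorithm of
\cite{GP13} rebuilds its matching in about $\min\{m,c^2\}$ time, once every
$\Theta(\epsilon c)$ updates. This is already well below $\sqrt m$ per update
unless $c$ is close to $\sqrt m$.

In that remaining case we treat high and low degrees separately. The subgraph
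induced by the vertices of high degree is stored as a preprocessed matrix. Most of
the other edges can be discarded. This lets us find maximal matchings in suitable
subgraphs quickly. A boosting procedure then turns $\epsilon^{-O(1)}$ such maximal
matchings into a nearly maximum one.

\subsection{Algorithm}

\subsubsection*{Trimming}

We discard edges three times, always by the following lemma. It is a variant of
the core subgraph of \cite{GP13} and of the degree-based sparsifiers of
\cite{PS16,Sol18}.

\begin{lemma}
\label{lem:trim}
Let $G'$ be a subgraph of $G$, and let $Y$ be a set of vertices that meets every
edge of $G$ missing from $G'$. Suppose that for every matching $M$ of $G'$, at most
$\beta$ vertices of $Y$ have all their $G'$-neighbors outside $Y$ covered by $M$.
Then $\mu(G')\ge\mu(G)-\beta$. Moreover, if $M$ is a maximal matching of $G'$, then
$V(M)\cup Y$ is a vertex cover of $G$ of size at most $2\mu(G)+\beta$.
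\end{lemma}

\begin{proof}
Take a maximum matching of $G$. Remove each of its edges that is missing from
$G'$, and mark one endpoint of that edge in $Y$. Now greedily match marked vertices
to exposed $G'$-neighbors outside $Y$. At most $\beta$ marked vertices remain
exposed, which proves the first claim.

For the second claim, $V(M)$ covers $G'$ and $Y$ covers the other edges. By
maximality, a vertex of $Y\setminus V(M)$ has all its $G'$-neighbors covered.
There are at most $\beta$ such vertices.
\end{proof}

\subsubsection*{Searching the dense part}

Let $G_0$ be a version of the graph with $m_0$ edges, where $m_0$ exceeds a large
constant. Let $b$ be the largest power of four with $b\le m_0^{1/(20\rho(m_0))}$,
and put
\[
\lambda=b^{1/16},\qquad \Delta=\sqrt{m_0}/\lambda,\qquad R=\lceil 2m_0/\Delta\rceil .
\]
Then $b^{\rho(b)}\le m_0^{1/20}\le R$ and $\Delta\ge m_0^{0.49}$.

\begin{definition}
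Let $Z$ be the set of vertices of degree more than $\Delta$ in $G_0$, so that
$|Z|\le R$. The \emph{index} of $G_0$ consists of:
\begin{itemize}
\item for each vertex of $Z$, the list of its neighbors outside $Z$;
\item the adjacency matrix of $G_0[Z]$, padded to $R$ rows and cut into blocks of
$b$ columns, with each block preprocessed by Theorem~\ref{thm:thin}.
\end{itemize}
\end{definition}

Building the index takes $\Ot(m_0)+O(R^2b^{\rho(b)-1})=O(m_0^{1.05})$ time.

\begin{lemma}
\label{lem:cross}
Given the index, a set $E^-$ of $O(m_0^{3/4})$ edges, and disjoint sets
$P,Q\subseteq Z$, we can find a maximal matching among the edges of $G_0-E^-$
between $P$ and $Q$ in $\Ot(\Delta^2)$ time.
\end{lemma}

\begin{proof}
Process the column blocks one after another. In a block, let $Q'$ be the set of
exposed vertices of $Q$ that belong to it. One product with the indicator vector of
$Q'$, corrected by the edges of $E^-$ in this block, gives every vertex its number
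of neighbors in $Q'$.

Now go through the exposed vertices $u\in P$. Subtract from the count of $u$ its
neighbors among the vertices of $Q'$ matched since the last product. If the result
is positive, scan the block for an exposed neighbor in $Q'$ and match $u$ to it.
Whenever $\sqrt b$ vertices have been matched since the last product, update $Q'$
and recompute the counts. Afterwards no exposed vertex of $P$ has an exposed
neighbor of $Q$ in this block, so the final matching is maximal.

A block needs at most $\sqrt b+1$ products, each of cost $O(Rb^{1/8})$, and at most
$R\sqrt b+b^2=O(R\sqrt b)$ adjacency tests. There are $O(R/b)$ blocks. The total
time is
\[
\Ot\bigl(R^2b^{-3/8}+|E^-|\sqrt b\bigr)=\Ot\bigl(m_0\lambda^{-4}+m_0^{0.77}\bigr)=\Ot(\Delta^2).
\qedhere
\]
\end{proof}

\subsubsection*{From maximal to nearly maximum}

A \emph{label query} to a graph gives integer labels to some of its vertices. The
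answer is a maximal matching among the edges whose endpoints are both labeled and
have different labels.

\begin{lemma}
\label{lem:boost}
For a graph $G$ on $N$ vertices and an integer $t\ge2$, a deterministic algorithm
finds a matching of size at least $\mu(G)-40N/t$. It uses $t^{O(1)}$ label queries
and $\Ot(N^{3/2})\,t^{O(1)}$ additional time.
\end{lemma}

Boosting with polynomial dependence on the accuracy is known for general graphs
\cite{MS25,BC25}. We give a short proof suited to our queries. It grows a sparse
subgraph $H$, and keeps a list of matchings of $H$ that spread their exposed
vertices as evenly as possible, like the egalitarian lottery of \cite{RSU05}.

For a spanning subgraph $H$ of $G$ and $X\subseteq V$, let $d_H(X)$ be the least
number of vertices of $X$ exposed by a matching of $H$. Thus $d_H(V)=N-2\mu(H)$. A
\emph{barrier} for $X$ in $H$ is a pair $(\cB,A)$ such that:
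\begin{itemize}
\item $\cB$ is a family of disjoint subsets of $X$, each inducing a factor-critical
subgraph of $H$, and $A$ is a vertex set disjoint from all of them;
\item every edge of $H$ leaving a member of $\cB$ ends in $A$;
\item $|\cB|-|A|=d_H(X)$.
\end{itemize}

To find a barrier, take two copies of $H$ and join each vertex outside $X$ to its
copy. A maximum matching of this graph exposes exactly $2d_H(X)$ vertices. The sets
of Fact~\ref{fact:ge} are invariant under exchanging the copies. No vertex outside
$X$ lies in $D$, since its component would be invariant and thus have even size.
So the components and the part of $A$ in one copy form a barrier.

An edge of $G$ \emph{violates} the barrier if it leaves a member of $\cB$ and does
not end in $A$. One label query finds a maximal matching of violating edges: give
each member its own positive label, leave $A$ unlabeled, and give label $0$ to all
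other vertices.

\begin{lemma}
\label{lem:slack}
Let $M$ be a random matching of $H$. Let $p(v)$ be the probability that $M$ exposes
$v$, and write $p(X)=\sum_{v\in X}p(v)$. Fix $0<\theta\le1$, let
$X=\{v:p(v)\ge\theta\}$, and let $F$ be a maximal matching of edges violating a
barrier $(\cB,A)$ for $X$ in $H$. If $H\cup F\subseteq H'\subseteq G$ and
$s=p(X)-d_{H'}(X)$, then
\[
d_H(V)\le d_G(V)+\theta N+73s/\theta^3 .
\]
\end{lemma}

\begin{proof}
Let $Y$ be the union of $\cB$. Call a member $B$ \emph{free} if no edge of $M$
leaves it, and let $\pi(B)$ be the probability of this. At least
$|\cB|-|A|=d_H(X)$ members are free. A free member has odd size, so it contains an
exposed vertex. Hence $p(B)\ge\pi(B)$, and
\[
p(X\setminus Y)+\sum_{B\in\cB}\bigl(p(B)-\pi(B)\bigr)\le p(X)-d_H(X)\le s .
\]
It follows that $|X\setminus Y|\le s/\theta$. It also follows that the members with
$\pi(B)<\theta|B|/2$ contain at most $2s/\theta$ vertices in total. Discard the
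edges of $F$ that meet those members. Every other member has $\pi(B)\ge\theta/2$
and $|B|\le2/\theta$. So from the remaining edges we can greedily choose a set
$F_0$ such that no member meets two of them and
\[
|F_0|\ge\tfrac{\theta}{4}\bigl(|F|-2s/\theta\bigr).
\]

Write each edge of $F_0$ as $uv$ with $u\in Y$, and call it \emph{usable} if the
member containing $u$ is free. The expected number of usable edges is at least
$\theta|F_0|/2$. Modify $M$ as follows. Delete its edges that meet an endpoint of a
usable edge, or a member containing such an endpoint. Insert the usable edges. In
each member that contains such an endpoint, insert a perfect matching of the other
vertices.

The result is a matching of $H'$ that fully covers these members. No vertex of $Y$
becomes exposed. Indeed, an edge of $H$ leaving a member ends in $A$, and an
endpoint $v\notin Y$ is outside $A$ and so has no $H$-neighbor in $Y$. Each usable
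edge therefore reduces the number of exposed vertices of $Y$ by at least one.
Taking expectations,
\[
p(X)-s=d_{H'}(X)\le p(Y)-\theta|F_0|/2+|X\setminus Y| .
\]
Thus $\theta|F_0|/2\le 2s/\theta$, which gives $|F|\le18s/\theta^3$.

Finally, every violating edge meets $V(F)$, so a matching of $G$ has at most $2|F|$
violating edges. Without them it exposes at least $|\cB|-|A|$ vertices. Hence
$d_G(V)\ge d_H(X)-4|F|$, and
\[
d_H(V)\le p(V)\le p(X)+\theta N\le d_H(X)+s+\theta N\le d_G(V)+\theta N+73s/\theta^3 .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
Put $K=t^5$. We keep a subgraph $H$ and matchings $M_1,\dots,M_K$ of $H$, all
initially empty. Let $\ell(v)$ be the number of these matchings that expose $v$. Put
$p(v)=\ell(v)/K$ and $X_i=\{v:\ell(v)\ge i\}$. The \emph{load} of a matching is the
sum of $\ell(v)$ over its exposed vertices. Repeat the following steps.
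\begin{enumerate}
\item For each $t^4<i\le2t^4$, find a barrier for $X_i$ in $H$ and a maximal
matching of edges violating it. Let $H'$ be $H$ together with all these edges.
\item Find a matching $M^*$ of $H'$ of minimum load. This is a maximum weight
matching for the edge weights $\ell(u)+\ell(v)$.
\item Let $\Gamma$ be the average load of $M_1,\dots,M_K$ minus the load of $M^*$.
If $\Gamma<N$, return a maximum matching of $H$. Otherwise replace an $M_j$ of
largest load by $M^*$, and set $H=H'$.
\end{enumerate}
A replacement changes each $\ell(v)$ by at most one. So it changes
$\sum_v\ell(v)^2$ by at most $-2\Gamma+N\le-N$. This sum starts at $K^2N$, so there
are at most $K^2+1$ iterations. In particular $H$ has $Nt^{O(1)}$ edges, and the
time bound follows from Facts~\ref{fact:static} and~\ref{fact:ge}.

The average load is $\sum_{i=1}^Kp(X_i)$. By Fact~\ref{fact:matroid}, the load of
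$M^*$ is $\sum_{i=1}^Kd_{H'}(X_i)$. So $\Gamma$ is the sum of the nonnegative
numbers $s_i=p(X_i)-d_{H'}(X_i)$. When the algorithm stops, some $i$ with
$t^4<i\le2t^4$ has $s_i<N/t^4$. Apply Lemma~\ref{lem:slack} to a uniformly random
$M_j$, with $\theta=i/K\in(1/t,2/t]$. It gives $d_H(V)\le d_G(V)+75N/t$, and so
$\mu(H)\ge\mu(G)-40N/t$.
\end{proof}

\subsubsection*{Rebuilding}

\begin{lemma}
\label{lem:rebuild}
There is a constant $a\ge2$ with the following property. Let $G$ have $m$ edges.
Suppose that we have the index of a graph $G_0$ with $m_0=\Theta(m)$ edges, and a
list of $O(m^{3/4})$ updates that turns $G_0$ into $G$. Given a vertex cover $C$ of
$G$ of size $c$ and an integer $k\ge2$, we can find a matching of size at least
$\mu(G)-6c/k$ and a vertex cover of size at most $3\mu(G)$ in time
\[
\Ot\bigl(c\cdot\min\{\sqrt m\,k,\ \Delta k^{a}\}\bigr).
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu(G)\le c$. We describe two methods and use the one with the smaller
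time bound.

The first is that of \cite{GP13}. Each vertex of $C$ keeps $2c$ of its edges, or all
of them if it has fewer. A vertex that omits an edge keeps at least $c+1$ neighbors
outside $C$, and a matching covers at most $c$ vertices outside $C$. So
Lemma~\ref{lem:trim} applies with $\beta=0$, where $Y$ consists of the vertices
that omit an edge. Fact~\ref{fact:static} and one greedy matching give both outputs
in $\Ot(c+k\min\{m,c^2\})$ time. This is always $\Ot(c\sqrt m\,k)$. It is
$\Ot(c\Delta k)$ if $c<\Delta$ or $c>m_0/\Delta$.

The second method handles $\Delta\le c\le m_0/\Delta$. Compute
$E^+=E(G)\setminus E(G_0)$ and $E^-=E(G_0)\setminus E(G)$ from the list of updates.

\emph{Step 1: remove edges.} Let $S$ consist of:
\begin{itemize}
\item the edges of $E^+$;
\item for each $u\in C\setminus Z$, all edges of $G_0-E^-$ at $u$;
\item for each $u\in C\cap Z$, any $\lceil k\Delta\rceil$ edges of $G_0-E^-$ from
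$u$ to vertices outside $Z$, or all of them if there are fewer.
\end{itemize}
The set $S$ has $O(ck\Delta)$ edges and is found in $\Ot(ck\Delta)$ time. Let
$G_1=S\cup(G_0[Z]-E^-)$, and let $Y_1\subseteq Z$ consist of the vertices that
omitted an edge in the third item. Then $Y_1$ meets every edge of $G$ missing from
$G_1$. A matching covers at most $2\mu$ vertices, and those outside $Z$ have degree
at most $\Delta$ in $G_0$. So at most $2\mu\Delta/(k\Delta)$ vertices of $Y_1$ have
all their kept neighbors covered. Lemma~\ref{lem:trim} applies with $\beta=2\mu/k$.

We can answer a label query to $G_1$ in $\Ot(ck\Delta)$ time. Rename the labels so
that they have $O(\log m)$ bits, and scan $S$ greedily. Then, for each bit position,
apply Lemma~\ref{lem:cross} to the labeled vertices of $Z$ that are still exposed,
split according to that bit. Each application costs $\Ot(\Delta^2)=\Ot(c\Delta)$. A
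query with distinct labels gives a maximal matching of $G_1$. By
Lemma~\ref{lem:trim}, this gives a vertex cover of $G$ of size at most $3\mu$.

\emph{Step 2: remove vertices.} Repeat $k$ times: find a maximal matching of $G_1$
between $C$ and the vertices outside $C$ not yet selected, and select its endpoints
outside $C$. Let $G_2$ be the subgraph of $G_1$ induced by $C$ and the selected
vertices. It has at most $2kc$ vertices. Let $Y_2\subseteq C$ be the set of vertices
that were matched all $k$ times. By maximality, $Y_2$ meets every edge of $G_1$
missing from $G_2$. Each vertex of $Y_2$ has $k$ partners outside $C$, and these
sets of partners are disjoint. So Lemma~\ref{lem:trim} again applies with
$\beta=2\mu/k$.

\emph{Step 3: boost.} Apply Lemma~\ref{lem:boost} to $G_2$ with $t=40k^2$. A label
query to $G_2$ is a label query to $G_1$. The matching found has size at least
$\mu(G_2)-2c/k\ge\mu-6c/k$. Since $\sqrt c\le\Delta$, the total time is
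$\Ot(c\Delta)\,k^{O(1)}$.
\end{proof}

\subsection{Worst-Case Bound}

We now spread the work over the updates, following \cite{GP13}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k=\lceil200/\epsilon\rceil$. Two background processes run independently.

The first works in \emph{epochs}. An epoch that starts with $m_0$ edges lasts
$\lceil m_0^{3/4}\rceil$ updates and builds the index of its starting graph. This
costs $O(m^{0.3})$ per update. At any time, the latest completed index satisfies
the hypothesis of Lemma~\ref{lem:rebuild}. While $m$ is bounded by a constant we use
only the first method of that lemma, which needs no index.

The second process works in \emph{rounds}. A round starts just after some update
$i$, with a vertex cover of size $c$ of the graph at that moment. It occupies the
updates $i,\dots,i+\ell$, where $\ell=\lfloor c/k\rfloor$. It applies
Lemma~\ref{lem:rebuild} to that version of the graph, using the latest index
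completed by then. Next it goes through the updates made since $i$. It removes the
deleted edges from the new matching, and adds one endpoint of each inserted edge to
the new cover. All this work is spread evenly over the round. At update $i+\ell$ the
new matching replaces the maintained one. Until the following replacement, an edge
deleted from the graph is also deleted from this matching. The next round starts at
update $i+\ell+1$ with the new cover, extended if that update is an insertion.

Let $\mu$ be the maximum matching size at the start of a round, and use primes for
the next round. We claim that $c\le4\mu+4$ in every round. This holds in the first
round. If it holds in one round, then $|\mu'-\mu|\le\ell+1$ gives
\[
c'\le3\mu+\ell+1\le3\mu'+4\ell+4
\qquad\text{and}\qquad
k\ell\le4\mu'+4\ell+8 .
\]
If $\ell\ge1$, the second inequality gives $(k-12)\ell\le4\mu'$, and so
$4\ell\le\mu'$. In either case $c'\le4\mu'+4$, which proves the claim.

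The matching computed in a round is used only up to update $i+\ell+\ell'$. If
$\mu=0$, then $\ell=\ell'=0$ and the matching is optimal. Otherwise $c\le8\mu$,
$\ell\le8\mu/k$, $\mu'\le3\mu$ and $\ell'\le24\mu/k$. The matching then starts with
at least $(1-48/k)\mu$ edges and is used for at most $32\mu/k$ further updates. Its
approximation ratio is at most
\[
\frac{1+32/k}{1-80/k}\le1+\epsilon .
\]

A round changes $m$ by at most a constant factor, and it lasts more than $c/k$
updates. So its cost per update is
\[
\Ot\bigl(\min\{\sqrt m\,k^2,\ \Delta k^{a+1}\}\bigr)
=\Ot\Bigl(\sqrt m\,k^2\min\{1,\ k^{a-1}/\lambda\}\Bigr)
=\Ot\bigl(\sqrt m\,k^3\lambda^{-1/(a-1)}\bigr).
\]
We have $\lambda=m^{\Omega(1/\rho(m))}$, which grows faster than every power of
$\log m$. The hidden logarithms in $m$ are therefore absorbed by halving the saving
in the exponent. Those in $k$ arise only in the term $\Delta k^{a+1}$ and are
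absorbed by increasing $a$. This proves the theorem with
$\delta(m)=\Omega(1/\rho(m))$.
\end{proof}

\section{Products with Thin Matrices}
\label{sec:thin}

This section proves Theorem~\ref{thm:thin}. Its notation is independent of
Section~\ref{sec:matching}. Put $h=\log b$, which we may assume is large. Fix a
prime $p$ with $b<p\le2b$. The entries of the product lie between $0$ and $b$, so it
suffices to compute them in $\F=\F_p$.

\subsection{Overview}

A row of the matrix is a linear form in $b$ bits, and a table of all its values is
too large. We replace a batch of rows by roughly as many forms in fewer bits, at the
price of a higher degree. After $O(\log^* h)$ such steps the forms have so few input
bits that they can be tabulated.

In one step, the rows of the batch become the coefficients of a polynomial. Column
$j$ gets \emph{signature} polynomials $\theta_{j,a}$, and the query $v$ is
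represented only by the few sums $x_a=\sum_jv[j]\theta_{j,a}$. From the point of
view of column $j$, the sum $x_a$ is either $0$ or $\theta_{j,a}$, plus noise from
the other columns. A majority vote recovers $v[j]$, up to error terms with many noisy
factors. These terms have unusually small exponents in the variables of column $j$.
Few monomials are of this kind, so we store no data on them and ignore them when
decoding.

Several ideas here have precedents. Confining unwanted terms to a small subspace is
interference alignment \cite{CJ08}. The split by majority is in the spirit of Croot,
Lev and Pach \cite{CLP17}. Codewords serve as nearly independent directions in the
Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{FLN02}. The formal roots of unity
are those of Sch\"onhage and Strassen \cite{SS71}.

\begin{definition}
A \emph{form of type $(N,\tau)$} is a multilinear function
\[
T(v_1,\dots,v_N)=\sum_{\mathbf j\in[2^\tau]^N}T[\mathbf j]\,v_1[j_1]\cdots v_N[j_N]
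\]
with coefficients in $\F$. A \emph{query} is a tuple $v=(v_1,\dots,v_N)$ of vectors
in $\{0,1\}^{2^\tau}$. An \emph{$(L,t)$-reduction} from one type to another consists
of three maps:
\begin{itemize}
\item an encoding, which turns $L$ forms $T_1,\dots,T_L$ of the first type into $t$
forms $T'_1,\dots,T'_t$ of the second type;
\item a query map, independent of the forms, which turns a query $v$ into $t$ queries
$v^{(1)},\dots,v^{(t)}$;
\item a decoding, which recovers $T_1(v),\dots,T_L(v)$ from
$T'_1(v^{(1)}),\dots,T'_t(v^{(t)})$.
\end{itemize}
\end{definition}

\subsection{Splitting the Arguments of a Form}

\begin{lemma}
\label{lem:split}
There is an absolute constant $C_0$, a power of two, with the following property.
Let $N\ge1$ and $4\le\tau\le h$, and let $r$ be a power of two with
$2\le r\le\tau/\log\tau$. There is an $(L,t)$-reduction from type $(N,\tau)$ to type
$\bigl((2r-1)N,\ \lfloor C_0\tau/r\rfloor\bigr)$ with
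\[
L\le t\le(4r)^5\cdot4^{N2^{-\tau}}\cdot L .
\]
The number $t$ is at most $2^{O(\tau(N+\log r))}$. The same bound holds for the
number of operations needed to construct the reduction, to encode, and to map a
query. Decoding takes $O(t\log t)$ operations in $\F$.
\end{lemma}

The rest of this subsection proves the lemma.

\subsubsection*{The ring and the clean monomials}

Put $D=256\tau$ and $q=2^{128}$. Choose words $\kappa(j)\in[q]^D$ for
$j\in[2^\tau]$, any two of which agree in at most $D/64$ positions. A greedy search
finds them, because each word excludes at most a fraction $2^Dq^{-D/64}=2^{-D}$ of
all words.

Put $g=\log(4r)$ and $K=4r\cdot16^g=(4r)^5$. Divide the arguments $1,\dots,N$ into
consecutive groups of $g$, the last of which may be smaller. If $s$ is the $\ell$-th
argument of its group, its \emph{scale} is $d_s=16^\ell$. Each group has its own
variables $z_{i,c}$, for $i\in[D]$ and $c\in[q]$. Arguments of the same group share
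these variables and differ only in scale. This sharing keeps the ring small.

There are $V=qD\lceil N/g\rceil$ variables in all. Let $\mathcal R$ be the ring of
polynomials over $\F$ in them, modulo the relations $z^K=1$ for every variable $z$.
It has $K^V=2^{O(\tau(N+\log r))}$ monomials.

For an argument $s$ and $j\in[2^\tau]$, the \emph{own variables} of $(s,j)$ are the
$D$ variables $z_{i,\kappa(j)_i}$ of the group of $s$. The \emph{residue} of such a
variable in a monomial is its exponent modulo $4rd_s$, taken in $[0,4rd_s)$. This is
well defined because $4rd_s$ divides $K$. The residue is \emph{high} if it is at
least $\frac{15}{4}rd_s$. A monomial is \emph{clean} if, for every pair $(s,j)$, at
least $D/32$ own variables have high residues.

\begin{claim}
\label{cl:clean}
The number $L$ of clean monomials is at least $4^{-N2^{-\tau}}K^V$.
\end{claim}

\begin{proof}
In a uniformly random monomial, the $D$ residues of a fixed pair $(s,j)$ are
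independent, and each is high with probability $1/16$. By the Chernoff bound, fewer
than $D/32$ are high with probability at most $e^{-D/128}=e^{-2\tau}$. So a group
with $g'$ arguments satisfies all its conditions with probability at least
\[
1-g'2^\tau e^{-2\tau}\ge1-g'2^{-\tau}\ge4^{-g'2^{-\tau}},
\]
where we used $g'2^{-\tau}\le1/2$. Different groups are independent.
\end{proof}

\subsubsection*{Signatures}

Choose $\cA\subseteq[2r]^D$ such that every $w\in[4r]^D$ differs in all coordinates
from some $a\in\cA$. A random $a$ works for a given $w$ with probability at least
$(1-\frac1{2r})^D\ge2^{-D/r}$. So greedy set cover finds $\cA$ with
\[
|\cA|\le2^{D/r}D\ln(4r)+1=2^{O(\tau/r)},
\]
where the last step uses $\log\tau\le\tau/r$. For $a\in\cA$ and
$\alpha=(\alpha_1,\dots,\alpha_{2r-1})\in\cA^{2r-1}$, define, in the variables of
the group of $s$,
\[
\theta_{s,j,a}=\prod_{i=1}^D\bigl(z_{i,\kappa(j)_i}^{\,d_s}-a_i\bigr),
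\qquad
\Theta_{s,j,\alpha}=\prod_{e=1}^{2r-1}\theta_{s,j,\alpha_e}.
\]

\begin{claim}
\label{cl:divide}
For every pair $(s,j)$, each $f\in\mathcal R$ can be written as
$f=\sum_\alpha f_\alpha\Theta_{s,j,\alpha}$ so that, in every monomial of every
$f_\alpha$, all own variables of $(s,j)$ have residue less than $(2r+1)d_s$.
\end{claim}

\begin{proof}
Write $y_i=z_{i,\kappa(j)_i}^{\,d_s}$, and let $2r<k\le4r$. The nodes $1,\dots,k$
are distinct in $\F$. So the polynomials in $y_1,\dots,y_D$ with all individual
degrees less than $k$ are spanned by the Lagrange polynomials
\[
\prod_{i=1}^D\ \prod_{c\in[k]\setminus\{w_i\}}(y_i-c),\qquad w\in[k]^D .
\]
Each of these is divisible by $\theta_{s,j,a}$ for some $a\in\cA$, and the quotient
has all individual degrees less than $k-1$. Apply this for $k=4r,4r-1,\dots,2r+2$.
It expresses any polynomial with individual degrees less than $4r$ as a combination
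of the $\Theta_{s,j,\alpha}$, whose coefficients have individual degrees at most
$2r$.

Every monomial of $\mathcal R$ is the product of a monomial in the $y_i$ with
exponents less than $4r$ and a monomial whose own residues are less than $d_s$.
Expanding the first factor proves the claim.
\end{proof}

\subsubsection*{Selecting a column by majority}

For a query $v$, define
\[
x_{s,a}=\sum_{j\in[2^\tau]}v_s[j]\,\theta_{s,j,a},
\qquad
\Phi_{s,j,\alpha}=\sum_{\substack{Y\subseteq[2r-1]\\|Y|\ge r}}\ 
\prod_{e\in Y}x_{s,\alpha_e}\prod_{e\notin Y}\bigl(\theta_{s,j,\alpha_e}-x_{s,\alpha_e}\bigr).
\]
Every variable has degree at most $(2r-1)d_s$ in $\Phi_{s,j,\alpha}$.

\begin{claim}
\label{cl:select}
Let $f=\sum_\alpha f_\alpha\Theta_{s,j,\alpha}$ be as in Claim~\ref{cl:divide}. Let
$\Psi$ be a polynomial in which every variable of the group of $s$ has degree at
most $rd_s/4$. Then no clean monomial occurs in
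\[
\Psi\cdot\Bigl(\sum_\alpha f_\alpha\Phi_{s,j,\alpha}-v_s[j]\,f\Bigr).
\]
\end{claim}

\begin{proof}
We first show that $\Phi_{s,j,\alpha}-v_s[j]\Theta_{s,j,\alpha}$ is a linear
combination of products $\prod_e\theta_{s,j_e,\alpha_e}$ in which $j_e\ne j$ for at
least $r$ indices $e$.

If $v_s[j]=0$, then $x_{s,a}$ involves only columns other than $j$, and each term of
$\Phi_{s,j,\alpha}$ has at least $r$ such factors. If $v_s[j]=1$, then
$\theta_{s,j,a}-x_{s,a}$ involves only columns other than $j$. The sum over
\emph{all} sets $Y$ equals $\Theta_{s,j,\alpha}$. Each set omitted from
$\Phi_{s,j,\alpha}$ has $|Y|\le r-1$, so its term has at least $r$ factors of the
form $\theta-x$.

Fix such a product, and fix $r$ indices $e$ with $j_e\ne j$. Let $n_i$ be the number
of these indices with $\kappa(j_e)_i=\kappa(j)_i$. Then $\sum_in_i\le rD/64$, so
fewer than $D/32$ positions $i$ have $n_i>r/2$. At any other position, the own
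variable $z_{i,\kappa(j)_i}$ occurs in at most $(r-1)+r/2$ factors, each time with
degree $d_s$. After multiplication by $f_\alpha$ and $\Psi$, its residue in every
monomial is less than
\[
(2r+1)d_s+\bigl(\tfrac32r-1\bigr)d_s+\tfrac14rd_s=\tfrac{15}4rd_s .
\]
So fewer than $D/32$ own variables of $(s,j)$ have high residues.
\end{proof}

\subsubsection*{The reduction}

Index the $L$ given forms by the clean monomials $z^\xi$. For
$\mathbf j\in[2^\tau]^N$ put
\[
f_{\mathbf j}=\sum_{z^\xi\text{ clean}}T_\xi[\mathbf j]\,z^\xi .
\]
Apply Claim~\ref{cl:divide} to $f_{\mathbf j}$ with the pair $(1,j_1)$. Apply it to
each resulting coefficient with the pair $(2,j_2)$, and continue in this way. We
obtain elements of $\mathcal R$, independent of the query, with
\[
f_{\mathbf j,\alpha^1,\dots,\alpha^{s-1}}
=\sum_{\alpha^s}f_{\mathbf j,\alpha^1,\dots,\alpha^s}\,\Theta_{s,j_s,\alpha^s}
\qquad(1\le s\le N).
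\]
For $0\le s\le N$ define
\[
Q_s=\sum_{\mathbf j}\ \prod_{u>s}v_u[j_u]\sum_{\alpha^1,\dots,\alpha^s}
f_{\mathbf j,\alpha^1,\dots,\alpha^s}\prod_{u\le s}\Phi_{u,j_u,\alpha^u}.
\]

\begin{claim}
\label{cl:decode}
The coefficient of each clean monomial $z^\xi$ in $Q_N$ is $T_\xi(v)$.
\end{claim}

\begin{proof}
We have $Q_0=\sum_\xi T_\xi(v)z^\xi$. The difference $Q_s-Q_{s-1}$ is a linear
combination of expressions as in Claim~\ref{cl:select}, with
$\Psi=\prod_{u<s}\Phi_{u,j_u,\alpha^u}$. Earlier groups use other variables, and
earlier arguments of the same group have scales $d_s/16,d_s/16^2,\dots$. So every
variable of the group of $s$ has degree at most $(2r-1)d_s/15\le rd_s/4$ in $\Psi$.
By Claim~\ref{cl:select}, $Q_s$ and $Q_{s-1}$ agree on the clean monomials.
\end{proof}

It remains to obtain $Q_N$ from the values of forms. Since $p$ is odd and $K$ is a
power of two, $\zeta$ is a principal $K$-th root of unity in the ring
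$\F[\zeta]/(\zeta^{K/2}+1)$. We evaluate $Q_N$ at the $K^V$ points $\omega$ whose
coordinates are powers of $\zeta$. Each value has $K/2$ coordinates in $\F$, so we
set $t=K^V\cdot K/2$. The inverse fast Fourier transform recovers $Q_N$ from these
$t$ numbers in $O(t\log t)$ operations. With Claim~\ref{cl:decode}, this is the
decoding. Claim~\ref{cl:clean} gives the stated bound on $t/L$.

Fix a point $\omega$. Compute each $x_{s,a}(\omega)$ over the integers, that is, in
$\mathbb Z[\zeta]/(\zeta^{K/2}+1)$. Its $K/2$ coefficients have absolute value at
most $2^\tau(2r+1)^D$. Write each of them in two's complement, using
$O(\tau\log r)$ bits. Let $v'_s(\omega)$ be the vector of all these bits, for all
$a\in\cA$, together with one coordinate equal to $1$. Its length is
\[
O\bigl(|\cA|\,K\,\tau\log r\bigr)=2^{O(\tau/r)} .
\]
For a suitable $C_0$ we can pad it with zeros to length
$2^{\lfloor C_0\tau/r\rfloor}$. It does not depend on the forms $T_\xi$.

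Both $x_{s,a}(\omega)$ and $\theta_{s,j,a}(\omega)-x_{s,a}(\omega)$ are linear
combinations of the coordinates of $v'_s(\omega)$, with coefficients independent of
the query. The polynomial $Q_N$ depends on the query only through the
$\Phi_{s,j,\alpha}$. So each term of $Q_N(\omega)$ is a fixed coefficient times
$2r-1$ such linear combinations for every $s$. Hence each of the $K/2$ coordinates
of $Q_N(\omega)$ is the value of a form of type
$((2r-1)N,\lfloor C_0\tau/r\rfloor)$. That form depends only on $\omega$ and the
$T_\xi$. Its query consists of $2r-1$ copies of each of
$v'_1(\omega),\dots,v'_N(\omega)$. This defines the encoding and the query map.

Finally, the sets $[q]^D$ and $[4r]^D$, the ring $\mathcal R$, the set of tuples
$(\mathbf j,\alpha^1,\dots,\alpha^N)$ and the coefficient arrays of the new forms
all have size $2^{O(\tau(N+\log r))}$. Each construction above takes time polynomial
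in these sizes. This proves Lemma~\ref{lem:split}.\qed

\subsection{Iterating the Split}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
A row is a form of type $(1,h)$. Starting from this type, we apply
Lemma~\ref{lem:split} as long as $\tau\ge\tau_0$, where the threshold $\tau_0$ is
fixed below and is at least a large constant. At type $(N,\tau)$ we let $r$ be the
smaller of $(2C_0)^N$ and the largest power of two not exceeding $\tau/\log\tau$.
Then $r\ge2C_0$, so $\tau$ decreases. Also $\log r=O(N)$, and $N\tau$ grows by a
factor of at most $2C_0$.

\emph{Number of steps.} A step with $r=(2C_0)^N$ requires $N\le\log h$, and it
replaces $N$ by at least $2^N$. So there are $O(\log^* h)$ such steps. Any other step
has $r>\tau/(2\log\tau)$, and it replaces $\tau$ by at most $2C_0\log\tau$. Two such
steps replace $\tau$ by at most $\log\tau$, so there are $O(\log^* h)$ of these as
well. Let $\sigma=O(\log^* h)$ bound the number of steps. This bound does not depend
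on $\tau_0$.

Put $B=(2C_0)^\sigma$, so that $N\tau\le Bh$ throughout. Now fix $\tau_0$ to be the
larger of the above constant and $\lceil\log(32\sigma B)\rceil$. Then
$\tau_0=O(\log^* h)$.

\emph{Composition.} Let step $i$ be an $(L_i,t_i)$-reduction, and put
$L=\prod_iL_i$ and $t=\prod_it_i$. Start with a batch of $L$ rows. After $i$ steps we
have $t_1\cdots t_i$ collections, each consisting of $\prod_{i'>i}L_{i'}$ forms that
share one query. To perform the next step, divide each collection into batches of
$L_{i+1}$ forms and encode them. The query map is the same for all these batches, so
the invariant is preserved. At the end there are $t$ forms, where
$t=2^{O(\sigma Bh)}$ and
\[
t/L\le(4h)^{5\sigma}\cdot4^{\sigma Bh2^{-\tau_0}}\le(4h)^{5\sigma}\,b^{1/16}.
\]

\emph{Preprocessing.} A query of the final type has at most
$Bh\,2^{\tau_0}=2^{O(\log^* h)}h$ bits. Divide the rows into $\lceil R/L\rceil$
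batches, padding the last one with zero rows. Encode every batch, and tabulate each
final form on all its queries. This takes $b^{2^{O(\log^* b)}}$ time per batch.

\emph{Query.} Compute the $t$ final queries once, in $2^{O(\sigma Bh)}$ time. They
serve as table addresses for all batches. For each batch, look up the $t$ values and
undo the steps in reverse order. Since $L_i\le t_i$, each step is undone in
$O(t\log t)$ operations. The time per batch is therefore
\[
O(\sigma\,t\log t)\le L\cdot h^{O(\sigma)}b^{1/16}=O(L\,b^{1/8}).
\]
Summing over the batches gives $O((R+L)b^{1/8})$. All the remaining terms are at
most $b^{\rho(b)}$ for a suitable nondecreasing $\rho(b)=2^{O(\log^* b)}$.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

A $(1+\epsilon)$-approximate maximum matching can be maintained deterministically, at
every density, in worst-case time that is below $\sqrt m$ by a nearly polynomial
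factor. The bound one would most like is $m^{1/2-\Omega(1)}\epsilon^{-O(1)}$, and we
have not proved it.

The only obstacle in our argument is the exponent $\rho$ in Theorem~\ref{thm:thin}.
Section~\ref{sec:matching} gives $\delta=\Omega(1/\rho)$ for any data structure with
those guarantees, so a constant $\rho$ would give a constant $\delta$. Our $\rho$
grows because each of the $O(\log^* b)$ splits needs fresh rows and enlarges $N\tau$
by a constant factor. It would also be of interest to lower the factor
$\epsilon^{-3}$ to $\epsilon^{-2}$, and to obtain the same worst-case bound for
weighted matchings.

\end{document}
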